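\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\pH}{{}^p\mathcal{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}

\title{$P=W$ with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I prove $P=W$ with arbitrary coefficients for generic $GL_n$ character varieties with full flags at the punctures, and over $\Z[1/n]$ for the twisted character varieties of closed surfaces. The tool is a form of hard Lefschetz which holds over the integers.
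\end{abstract}

\maketitle

Let $C$ be a smooth projective complex curve of genus $g$, with marked points $D=p_1+\cdots+p_r$, where $r\ge1$ and $2g-2+r>0$. Fix $n\geq 2$ and put
$$m=n(n-1)/2,\qquad \nu=n(g-1)+1+(2g-2+r)m.$$
Let $t_{a,i}\in\C^*$, for $a\le r$ and $i\le n$, have product $1$. We assume them generic: $\prod_a\prod_{i\in I_a}t_{a,i}\ne1$ whenever the sets $I_a$ have a common size strictly between $0$ and $n$. We write $X_B$ for the moduli space of rank $n$ local systems on $C\setminus D$ with an invariant full flag at each $p_a$, the monodromy acting on the $i$-th graded line by $t_{a,i}$. These local systems are irreducible, so $X_B$ is smooth of dimension $2\nu$.

We write $X_D$ for the moduli space of stable parabolic Higgs bundles of rank $n$ with full flags along $D$ and residues strictly lowering the flags, for some degree and generic weights. It is also smooth of dimension $2\nu$, and has a proper Hitchin map $h:X_D\to A\cong\A^\nu$ \cite{Y}. Suppose that the $t_{a,i}$ have absolute value one and are distinct for each $a$. Then nonabelian Hodge theory \cite{Si} identifies $X_B$ topologically with $X_D$ for the corresponding weights. We call these a \emph{matched pair}.

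For a commutative ring $R$, the cohomology with coefficients in $R$ has three filtrations.
\begin{itemize}
\item The \emph{perverse} filtration $P_k\rH^j(X_D,R)$ is the image of $\rH^j(A,{}^p\tau_{\le k+\nu}Rh_*R)$. By \cite{dCM}, $P_{j-s}\rH^j$ is the kernel of restriction to $h^{-1}(\Lambda)$, for a general affine subspace $\Lambda\subset A$ of dimension $s-1$.
\item The \emph{weight} filtration $W_{j+i}\rH^j(X_B,R)$ is the image of $\rH^j(\overline X_B,\tau_{\le i}R\iota_*R)$, for a normal crossings compactification $\iota:X_B\to\overline X_B$. It does not depend on the compactification, by \cite{GS} and Poincar\'e duality.
\item The \emph{coniveau} filtration $N^s\rH^j(X_B,R)$ consists of the classes which vanish off some closed algebraic subset of codimension at least $s$.
\end{itemize}
The $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM} is the identity
\begin{equation}\label{eq:rational}
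P_k\rH^j(X_D,\Q)=W_{2k}\rH^j(X_B,\Q).
\end{equation}
It was posed for closed surfaces, and proved there in \cite{MS,HMMS,MSY}, starting from Shende's calculation of the weights of the tautological classes \cite{Sh}. For matched pairs it is proved in \cite{HMMS}. Su has since extended it to all reductive groups \cite[Thm.~A, Cor.~B]{Su}.

These results are all in characteristic zero, and their methods are tied to it: the decomposition theorem, hard Lefschetz, and representations of $\mathfrak{sl}_2$. Modulo a prime, hard Lefschetz fails even for abelian varieties. Nor does \eqref{eq:rational} say much about other coefficients. In general the integral filtrations need not be saturated, and the modular ones need not be their reductions.

Our aim is to prove $P=W$ for all coefficients. To state the result we need a characteristic class. Let $X$ be $X_B$ or $X_D$. Scalars act with weight one on the first graded line at $p_1$, so there is a universal family, which we normalize to make this line trivial. For $X_D$ this gives a vector bundle $\cE$ on $X\times C$. For $X_B$ we get a topological bundle $\cE$ as follows. Split the flag continuously along a small circle about each $p_a$, use fixed logarithms of the $t_{a,i}$ to trivialize the graded lines along the circle, and glue in their sum over the disc. With $\pi_!$ the pushforward along $C$ in K-theory, we take the total Chern classes
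$$c=c(\pi_!\cE),\qquad \hat c=c(\pi_!\cE\otimes\cE_{p_1}^\vee).$$
The second is unchanged when $\cE$ is twisted by a line bundle on $X$. It will be used for closed surfaces.

\begin{Theorem}
Let $X_B,X_D$ be a matched pair and $R$ any commutative ring.
\begin{enumerate}
\item[(i)] For all $j,k$,
$$P_k\rH^j(X_D,R)=W_{2k}\rH^j(X_B,R)=W_{2k+1}\rH^j(X_B,R)=N^{j-k}\rH^j(X_B,R).$$
For $R=\Z$ the graded pieces are free, and the filtration for general $R$ is obtained from this one by tensoring with $R$.
\item[(ii)] The decomposition theorem holds over $\Z$: $\;Rh_*\Z\cong\bigoplus_i\pH^i(Rh_*\Z)[-i]$.
\item[(iii)] Curious hard Lefschetz holds over $R$, in the following form. For all $s,l$, cup product with $c$ induces an isomorphism
$$\bigoplus_{k\le l}\gr^W_{2k}\rH^{k+s}(X_B,R)\xrightarrow{\ \sim\ }\bigoplus_{k\ge2\nu-l}\gr^W_{2k}\rH^{k+s}(X_B,R).$$
\end{enumerate}
\end{Theorem}

The identity \eqref{eq:rational} is an input to the proof. What we add is a replacement for hard Lefschetz, suggested by \cite{Sh}. On a closed surface, Shende's theorem bounds the weight of $\ch_i(\pi_!\cE)$ by $2i+2$, which is less than $4i$ for $i>1$. So the integral class $c_i$ equals $c_1^i/i!$ modulo lower weights. That is, the Chern classes supply divided powers of the Lefschetz operator. We use all of them at once.

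Let $V=\bigoplus V^k$ be a graded object in an abelian category, with finitely many nonzero pieces. Suppose given maps $c_i:V^k\to V^{k+2i}$ for $i\ge1$, and put $c=1+\sum c_i$. We call $V$ \emph{Lefschetz with centre $\nu$} if, for every $l$, the map
\begin{equation}\label{eq:L}
c:V^{\le l}\longrightarrow V/V^{<2\nu-l}
\end{equation}
is an isomorphism. This property is preserved by additive functors. For a fixed centre, it passes to kernels and cokernels of degree zero maps commuting with $c$, and the five lemma applies to it.

Now let $H$ be a graded group with operators $c_i$, and a finite decreasing filtration $F$ by graded subgroups which they preserve. We call $H$ \emph{filtered Lefschetz} with centre $\nu$ if $\bigoplus_k\gr_F^sH^{k+s}$ is Lefschetz with centre $\nu$ for every $s$. On $X_D$ we will take $F^s\rH^j=P_{j-s}\rH^j$, and on $X_B$ we will take $F=N$.

\begin{lemma}\label{lem:formal}
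In (b)--(d), all maps commute with the $c_i$ and all centres are equal to $\nu$.
\begin{enumerate}
\item[(a)] Let $\theta\in\bigwedge^2\Z^{2\gamma}$ be unimodular and let $e\in R^\times$. Then $\bigwedge^*R^{2\gamma}$, with $c=\exp(e\theta)$, is Lefschetz with centre $\gamma$.
\item[(b)] A map of negative degree between Lefschetz objects is zero.
\item[(c)] Consider a bounded spectral sequence with $d_\rho:E_\rho^{s,k}\to E_\rho^{s+\rho,k-\rho+1}$, on which $c_i$ acts with bidegree $(0,2i)$. If every $E_2^{s,\bullet}$ is Lefschetz, it degenerates at $E_2$.
\item[(d)] A filtered map of degree zero between filtered Lefschetz groups is strict, and its image is filtered Lefschetz.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_k=V^{\le k}$ and $B_l=cV^{\le l}$. Condition \eqref{eq:L} says that $V=A_{k-1}\oplus B_{2\nu-k}$ for all $k$. Equivalently, $V$ has a grading whose $k$-th piece is $A_k\cap B_{2\nu-k}$ and which splits both filtrations.

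(a) For $\gamma=1$ and $\theta=xy$, the pieces of such a grading are spanned by $1$, by $x,y$, and by $1+exy$. The general case is a tensor product of these.

(b) The map takes $A_k\cap B_{2\nu-k}$ into $A'_{k-1}\cap B'_{2\nu-k}=0$.

(c) For $\rho\ge2$ the differential has negative degree in $k$. Apply (b) and induct on $\rho$.

(d) View the map $f$ as a filtered two-term complex. The first page of its spectral sequence consists of the kernels and cokernels of the $\gr^s f$, which are Lefschetz. The later differentials raise $s$ and preserve $k+s$, so they vanish by (b). Thus $f$ is strict. Hence $\gr(\operatorname{im}f)=\operatorname{im}(\gr f)$, which is Lefschetz.
\end{proof}

This is modelled on Deligne's degeneration criterion \cite{D1} and his opposite filtrations \cite[\S1.2]{D2}. A rational version of (d) is in \cite[\S3]{HMMS}.

There are four geometric inputs, proved in the appendices. They do not require a matched pair.

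\begin{lemma}\label{lem:dol}
The perverse sheaves $\cP^k=\pH^{k+\nu}(Rh_*\Z)$ on $A$ are torsion free, and $\cP^\bullet$ is Lefschetz with centre $\nu$ for $c$. The same holds for $\hat c$ after inverting $n$.
\end{lemma}

Recall the coniveau spectral sequence \cite{BO} of a smooth variety $Y$:
$$E_1^{s,k}=\bigoplus_{\operatorname{codim}y=s}\rH^{k-s}(\C(y),R)\ \Longrightarrow\ \rH^{s+k}(Y,R).$$
Here $\rH^*(\C(y),R)$ is the colimit of the cohomologies of the Zariski open subsets of $\overline{\{y\}}$. This is a spectral sequence of $\rH^*(Y,R)$-modules. From $E_2$ on it is the Leray spectral sequence for the map from the analytic to the Zariski topology.

\begin{lemma}\label{lem:betti}
For $Y=X_B$ and any $R$, each $E_2^{s,\bullet}$ is Lefschetz with centre $\nu$ for $c$. The same holds for $\hat c$ if $n\in R^\times$. The motive of $X_B$, with integer coefficients, is an iterated extension of Tate motives $\Z(k)[l]$.
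\end{lemma}

\begin{lemma}\label{lem:torsion}
$\rH^*(X_D,\Z)$ is torsion free. So is the cohomology of the moduli space of stable Higgs bundles of coprime rank and degree on a closed curve.
\end{lemma}

\begin{lemma}\label{lem:weights}
For smooth $Y$ and any $R$, we have $N^{j-k}\rH^j(Y,R)\subset W_{2k}\rH^j(Y,R)$. If the motive of $Y$ is an iterated extension of Tate motives, then also $W_{2k+1}\rH^j(Y,R)\subset N^{j-k}\rH^j(Y,R)$.
\end{lemma}

\begin{proof}[Proof of the Theorem]
Put $K=Rh_*\Z$. For any complex $T$ on $A$, the perverse truncations of $K$ give a spectral sequence
$$E_2^{s,k}=\Hom(T,\cP^k[s-\nu])\Longrightarrow\Hom(T,K[s+k]).$$
The maps $c_i:K\to K[2i]$ act on it, so it degenerates by Lemmas \ref{lem:dol} and \ref{lem:formal}(c). Taking $T=\cP^k[-k-\nu]$, the identity of $\cP^k$ lifts to a map $T\to K$. The sum of these lifts is an isomorphism, which proves (ii).

As $\cP^k$ is torsion free, $\cP^k\otimes^L\Z/e$ is perverse for all $e$. Passing to direct sums and filtered colimits, so is $\cP^k\otimes^LR$. Therefore $\rH^*(X_D,R)$ is filtered Lefschetz. So is $\rH^*(X_B,R)$, by Lemmas \ref{lem:betti} and \ref{lem:formal}(c). By Lemmas \ref{lem:betti} and \ref{lem:weights}, $N^{j-k}\rH^j=W_{2k}\rH^j=W_{2k+1}\rH^j$ on $X_B$. This proves (iii).

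Now take $R=\Z$, and let $H$ be the cohomology with either filtration. Multiplication by a positive integer $e$ is strict by Lemma \ref{lem:formal}(d), that is, $F^s\cap eH=eF^s$. Since $H$ is torsion free by Lemma \ref{lem:torsion}, so is $H/F^s$. Thus $P_k\rH^j$ and $N^{j-k}\rH^j$ are saturated subgroups of one lattice. They have the same rational span by \eqref{eq:rational}, so they are equal.

Finally, the graded pieces are free, so $H\otimes R$ is filtered Lefschetz. On either side, $H\otimes R\to\rH^*(X,R)$ is a filtered bijection. It is strict by Lemma \ref{lem:formal}(d), and (i) follows.
\end{proof}

\begin{corollary}
The integral Hodge conjecture holds for the character variety of a matched pair: a class in $\rH^{2k}(X_B,\Z)$ whose rational image has weight $2k$ is the class of an algebraic cycle. Moreover, homological and algebraic equivalence of integral cycles agree on $X_B$.
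\end{corollary}

\begin{proof}
By saturation the class lies in $N^k\rH^{2k}$, which is the group of cycle classes. The group of cycles modulo algebraic equivalence is $E_2^{k,k}$ \cite{BO}, and the spectral sequence degenerates.
\end{proof}

The description of $P$ by affine subspaces makes sense in any cohomology theory, as does coniveau. So we can ask for $P=W$ there too.

\begin{corollary}
Let $\mathsf G^*$ be a generalized cohomology theory with torsion free coefficients, such as complex K-theory or complex cobordism. Let $X_B,X_D$ be a matched pair and $\Lambda\subset A$ a general affine subspace of dimension $s-1$. A class in $\mathsf G^*(X_D)=\mathsf G^*(X_B)$ vanishes on $h^{-1}(\Lambda)$ if and only if it vanishes off a closed algebraic subset of $X_B$ of codimension at least $s$.
\end{corollary}

\begin{proof}
Let $O$ range over the complements of such subsets. It suffices to show that $\rH^*(h^{-1}(\Lambda),\Z)$ and $\varinjlim\rH^*(O,\Z)$ are torsion free. For then the Atiyah--Hirzebruch spectral sequences degenerate, so $\mathsf G^*(h^{-1}(\Lambda))$ and $\varinjlim\mathsf G^*(O)$ are torsion free. Both kernels can then be computed rationally, where they agree by the Theorem.

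By (ii), the first group is a sum of groups $\rH^{i-\nu}(\Lambda,\cP^k|_\Lambda)$, which vanish for $i>s-1$. The $e$-torsion in such a group is the cokernel of
$$\rH^{i-1-\nu}(\Lambda,\cP^k|_\Lambda)\to\rH^{i-1-\nu}(\Lambda,(\cP^k/e)|_\Lambda).$$
For $i\le s-1$ the Lefschetz hyperplane theorem for perverse sheaves \cite{dCM} lets us replace $\Lambda$ by $A$ here. The cokernel then vanishes by Lemma \ref{lem:torsion}.

The second group is computed by the coniveau spectral sequence truncated to the columns below $s$. Its $E_2$ page agrees with that of $X_B$ in the columns below $s-1$, so it degenerates and those columns are free. Column $s-1$ is an extension of a subgroup of $E_1^{s,\bullet}$ by $E_2^{s-1,\bullet}(X_B)$. The groups $\rH^*(\C(y),\Z)$ are torsion free by the Bloch--Kato theorem \cite[Thm.~3.1]{CTV}, so this column is torsion free too.
\end{proof}

We turn to the original setting of \cite{HRV,dCHM}. Let $g\ge2$ and let $d$ be prime to $n$. Write $M_D$ for the moduli space of stable Higgs bundles on $C$ of rank $n$ and degree $d$. Write $M_B$ for the corresponding twisted character variety, whose points are local systems on $C\setminus p_1$ with monodromy about $p_1$ a fixed primitive $n$-th root of unity $\zeta$. Both have dimension $2\nu_0$, where $\nu_0=n^2(g-1)+1$. The three filtrations are defined as before, with $\nu_0$ in place of $\nu$.

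Let $E$ be a universal bundle on $M_D\times C$. We use Markman's integral generation theorem \cite[Thm.~3]{Ma}: the ring $\rH^*(M_D,\Z)$ is generated by the Chern classes of the K\"unneth factors of $E$ in topological K-theory.

\begin{corollary}\label{cor:closed}
Let $R$ be $\Z[1/n]$, or any ring in which $n!$ is invertible. Then
$$P_k\rH^j(M_D,R)=W_{2k}\rH^j(M_B,R)=W_{2k+1}\rH^j(M_B,R)=N^{j-k}\rH^j(M_B,R).$$
The graded pieces are free, and the isomorphisms of (iii) hold with $\hat c$ and $\nu_0$ in place of $c$ and $\nu$. In particular $P=W$ holds with $\Z_\ell$ coefficients for $\ell\nmid n$, and with $\F_\ell$ coefficients for $\ell>n$.
\end{corollary}

\begin{proof}
We add a flag at $p_1$, as in \cite{Me,HMMS}. Take $r=1$, so that $\nu=\nu_0+m$. Let $X_B$ have all eigenvalues equal to $\zeta$. Let $X_D$ have degree $d$, and weights so close together that they do not affect stability. We treat the two sides separately, and drop the subscripts.

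Let $\iota:Q\hookrightarrow X$ be the locus where the monodromy is scalar, respectively where the residue vanishes. It is a bundle of flag varieties $q:Q\to M$, of relative dimension $m$. It is the zero scheme of a section of the bundle of endomorphisms which strictly lower the flag. So its normal bundle is the relative cotangent bundle of $q$. Put
$$a=\iota_*q^*:\rH^*(M)\to\rH^{*+2m}(X),\qquad b=q_*\iota^*:\rH^{*+2m}(X)\to\rH^*(M).$$
Then $ba=\pm n!$, so $a$ is injective by Lemma \ref{lem:torsion}.

We have $aF^s\subset F^{s+m}$ and $bF^{s+m}\subset F^s$. On the Betti side this is because pullback preserves coniveau, being a map of Leray spectral sequences, while proper pushforward shifts it by the relative dimension. On the Dolbeault side, the Hitchin base of $M$ is a linear subspace of $A$ of codimension $m$. The maps $a,b$ come from maps between $Rh_*R$ and the direct image from $M$ shifted by $[-2m]$, and we apply perverse truncation.

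On $Q\times C$, the bundle $\cE$ is the pullback of $E$ twisted by a line bundle on $Q$. On the Betti side this holds for a suitable choice of $\log\zeta$. Indeed, nonabelian Hodge theory equips the underlying smooth bundle with a connection of fixed scalar curvature, which we may concentrate near $p_1$, and isomorphisms of the resulting local systems are unique up to scalars (cf.\ \cite[\S5]{HT}). Thus $\hat c|_Q$ is pulled back from $M$, and $a,b$ commute with $\hat c$.

Next, $b$ is surjective. Choose integers $x,y$ with $x(d+n(1-g))+yn=1$. Twisting $\cE$ by a line bundle twists $(\det\pi_!\cE)^x\otimes(\det\cE_{p_1})^y$ by that same line bundle. Renormalize $\cE$ and $E$ so that these determinants are trivial. Then $\cE|_{Q\times C}\cong q^*E$, so Markman's generators extend to $X$. So do the Chern classes of the graded lines of the flag. Hence $\iota^*$ is onto. So is $q_*$, since $Q$ is topologically the flag bundle of $E_{p_1}$.

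By Lemmas \ref{lem:dol} and \ref{lem:betti}, $\rH^*(X,R)$ is filtered Lefschetz for $\hat c$. So the endomorphism $ab$ is strict. Suppose $a(z)\in F^{s+m}$. As $b$ is onto, $a(z)$ lies in the image of $ab$, so $a(z)=ab(z')$ for some $z'\in F^{s+m}$. Then $z=b(z')\in F^s$. We conclude that
\begin{equation}\label{eq:induced}
F^s\rH^*(M,R)=a^{-1}F^{s+m}\rH^{*+2m}(X,R).
\end{equation}
Thus $a$ identifies $\rH^*(M,R)$ with the image of $ab$, up to shifts, and $\rH^*(M,R)$ is filtered Lefschetz with centre $\nu_0$.

On the Betti side $a$ is induced by a map of motives, and raises weights by $2m$. So \eqref{eq:induced} and Lemma \ref{lem:weights} give $N^{j-k}=W_{2k}=W_{2k+1}$ on $\rH^j(M_B,R)$. Now repeat the last two paragraphs of the proof of the Theorem, with $\Z[1/n]$ in place of $\Z$, using rational $P=W$ for $M$. The case of $\Z_\ell$ follows by flat base change.
\end{proof}

\begin{remark}
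Some restriction at the primes $\ell\mid n$ is necessary: Corollary \ref{cor:closed} is false for $R=\F_\ell$. Let $x=c_1(E_{p_1})$. On a general Hitchin fibre, $E_{p_1}$ is a sum of $n$ topologically isomorphic line bundles. So $x\bmod\ell$ lies in $P_1\rH^2(M_D,\F_\ell)$. It is nonzero, because the generator of $\rH^2$ of the moduli space of stable bundles with fixed determinant is an integer combination of $x$ and $n\,c_1(\pi_!E)$ \cite{DN}. On the other hand $\rH^2(M_B,\Z)$ is torsion free and rationally of weight $4$ \cite{HRV,Sh}. So all divisor classes vanish, and $N^1\rH^2(M_B,\F_\ell)=0$.
\end{remark}

This example separates $P$ from $N$. I do not know whether $P=W$ itself holds for closed surfaces at the primes dividing $n$, or with $\F_\ell$ coefficients for the other primes below $n$.

The two appendices which follow run in parallel. Each reduces \eqref{eq:L} to Lemma \ref{lem:formal}(a), for the first cohomology of a surface of genus $\nu-\delta$ covering $C$. On the Dolbeault side this surface is the normalization of a spectral curve with $\delta$ nodes. On the Betti side it is attached to a stratum of codimension $\delta$. In both cases, what makes the argument work over $\Z$ is that the intersection form of a closed surface is unimodular.

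\subsection*{Appendix: compactified Jacobians}

We first treat families of integral curves. The reduction to nodal curves follows Migliorini and Shende \cite{MiS1,MiS2}, who work rationally.

\begin{lemma}\label{lem:jac}
Consider a flat projective family of integral, locally planar curves of arithmetic genus $\gamma$ over a smooth base $B$, with a section through the smooth locus. Let $f:J\to B$ be its compactified Jacobian in some degree, and suppose $J$ is smooth. Let $\cF$ be the universal sheaf, trivialized along the section, and let $c=c(\pi_!\cF)$. Then the sheaves $\cP^k=\pH^{k+\dim B}(Rf_*\Z)$ are torsion free. For each $e\ge1$, $\cP^\bullet\otimes\Z[1/e]$ is Lefschetz with centre $\gamma$ for $c^e$.
\end{lemma}

In particular $Rf_*\Z$ splits, by the argument given for (ii).

\begin{proof}
The statement is local on $B$. Suppose first that the family of pointed curves is versal. Write $\delta(v)$ for the arithmetic minus the geometric genus of the curve over $v$. We use two facts.
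\begin{itemize}
\item The locus where $\delta(v)=\delta$ has pure codimension $\delta$, and nodal curves are dense in it \cite{DH}.
\item $J$ is smooth, and one subspace of $T_vB$ of codimension $\delta(v)$, given by the conductor ideal, lies in the image of $df$ at every point over $v$ \cite{FGS}.
\end{itemize}
Let $\Xi\subset T^*B$ consist of the covectors annihilating the image of $df$ at some point of the fibre. The fibre of $\Xi$ over $v$ has dimension at most $\delta(v)$. The singular support of $Rf_*\Z$ lies in $\Xi$. So does that of any subquotient of a $\cP^k$, since singular support is detected by vanishing cycles and these are exact on perverse sheaves \cite[\S\S5.4, 8.6, 10.3]{KS}.

Let $\cN$ be the kernel of multiplication by a positive integer on $\cP^k$. Or else let it be the kernel or cokernel of one of the maps \eqref{eq:L} for $c^e$, with $e$ inverted. Suppose $\cN\ne0$, and let $Y$ be an irreducible component of its support. Let $v$ be a general point of $Y$ and $\delta=\delta(v)$. The conormal variety of $Y$ lies in $\Xi$, so $\operatorname{codim}Y\le\delta$. By the first fact, equality holds and the curve over $v$ has exactly $\delta$ nodes.

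If $\delta=0$ then $f$ is smooth near $v$ and $c$ restricts to $\exp(-\theta)$ on the Jacobians. So $\cN=0$ near $v$ by Lemma \ref{lem:formal}(a), a contradiction.

Otherwise, near $v$ we have $Y=\{u_1=\cdots=u_\delta=0\}$, where the coordinate $u_i$ smooths the $i$-th node. Put $u=\sum u_i$, and let $\phi_u$ be the perverse vanishing cycle functor. Near $v$ the support of $\cN$ is $Y$, so $\phi_u\cN=\cN$.

At a point of $J$, the $u_i\circ f$ are functions of disjoint sets of local coordinates. We have $u_i\circ f=x_iy_i$ if the sheaf is not locally free at the $i$-th node, and otherwise $u_i\circ f$ is itself a coordinate. So the critical locus $J'$ of $u\circ f$ consists of the pushforwards of line bundles on the normalizations. It is a smooth family $f':J'\to Y$ of Jacobians of dimension $\gamma-\delta$, and the Hessian is nondegenerate on its normal bundle. The two isotropic lines of $x_iy_i$ are labelled by the two branches of the node. Ordering the branches therefore gives a maximal isotropic subbundle of the normal bundle. Hence the rank one local system of vanishing cycles on $J'$ is trivial. By proper base change,
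$$\phi_u\cP^k=R^{k-\delta}f'_*\Z\,[\dim Y],$$
and $c$ acts through its restriction to $J'$.

Pushing forward from the normalization does not change cohomology. So on each fibre of $f'$, Riemann--Roch gives $\ch(\pi_!\cF)=\mathrm{const}-\theta$, and $c=\exp(-\theta)$. By Lemma \ref{lem:formal}(a), $\phi_u\cP^\bullet$ is torsion free and, with $e$ inverted, is Lefschetz for $c^e$ with centre $(\gamma-\delta)+\delta$. As $\phi_u$ is exact, $\phi_u\cN=0$, again a contradiction.

A general family is locally pulled back from a versal one. Since $J$ is smooth of dimension $\dim B+\gamma$, the classifying map is transverse to the versal compactified Jacobian. That is, it is noncharacteristic for $\Xi$. Up to shift, pullback is then exact on perverse sheaves with singular support in $\Xi$ \cite[\S10.3]{KS}. The assertions follow from the versal case.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dol}]
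As in \cite{HMMS}, we deform the residues to make all spectral curves integral. Choose $\lambda_{a,i}\in\C$ with sum zero, distinct for each $a$, and generic in the additive sense. Let $\mathcal X\to\A^1$ be the moduli space of stable parabolic Higgs bundles whose residue preserves the flags and acts on the graded lines by $u\lambda_{a,i}$, for $u\in\A^1$. Its fibre at $0$ is $X_D$.

This family is smooth. Indeed, by stability the deformation complex with fixed residual eigenvalues has $\rH^2=\C$, and the resulting obstruction to varying the eigenvalues is just their sum. The Hitchin map $\tilde h:\mathcal X\to\mathcal A$ is proper \cite{Y}. Here $\mathcal A\cong A\times\A^1$ is the space of characteristic polynomials with the prescribed polar parts. The classes $c,\hat c$ extend to $\mathcal X$.

For $u\ne0$ a spectral curve is \'etale over $D$, hence reduced. It is irreducible, since the residue theorem applied to a component would contradict genericity. Its arithmetic genus is $\nu$. Stability is automatic, and the flags are determined by the eigenspaces of the residues. By \cite{BNR}, $\tilde h$ is thus a compactified Jacobian over $u\neq0$, and $\pi_!\cE=\pi_!\cF$.

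The eigenvalues at $p_1$ give $n$ sections $\sigma_i$ through the smooth locus. We have $\cE_{p_1}=\bigoplus\sigma_i^*\cF$, with $\sigma_1^*\cF$ trivial. The smooth locus of a spectral curve is connected, so all the $\sigma_i^*\cF$ are topologically trivial on each fibre of $\tilde h$. Hence $\hat c=c^n$ over small open subsets of the base. Lemma \ref{lem:jac}, with $e=1$ and $e=n$, gives our assertions over $u\ne0$.

Since $\mathcal X\to\A^1$ is smooth and $\tilde h$ is proper, the nearby cycles of $R\tilde h_*\Z$ at $u=0$ are $Rh_*\Z$, compatibly with cup products. Nearby cycles, suitably shifted, are exact on perverse sheaves. So they preserve torsion freeness and the isomorphisms \eqref{eq:L}.
\end{proof}

\subsection*{Appendix: spectral covers of local systems}

Here we prove Lemma \ref{lem:betti}. The stratification, and the surface attached to each stratum, are variants of those in Mellit's proof of rational curious hard Lefschetz \cite{Me}. We need the integral class $c$ on each stratum, so we give the construction in full.

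\smallskip\noindent\emph{Strata.}
Let $C^\circ$ be the complement of small open discs about the $p_a$, and mark a point on each boundary circle. Cut $C^\circ$ into a polygon along $2g+r-1$ arcs joining marked points. A point of $X_B$ gives a flag at each marked point.

Fix the relative position $w_\epsilon\in S_n$ of the flags at the two ends of each arc $\epsilon$. If $w_\epsilon\neq1$, subdivide $\epsilon$ into $|w_\epsilon|$ segments according to a fixed reduced word. There are unique flags at the new vertices whose consecutive relative positions are the letters of that word.

Let $V$ be the space of flat sections on the polygon. Its corners, including the new ones, carry flags $F_0,\dots,F_{\kappa-1},F_\kappa=F_0$ in $V$. Consecutive flags are equal or differ in one step. Triangulate the polygon by the diagonals from corner $0$, and fix the relative position $y_j$ of each pair $(F_0,F_j)$.

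These choices partition $X_B$ into locally closed subsets. They are defined by successive Bruhat conditions, so they can be ordered to make each initial union open. Let $Z$ be a nonempty one.

\smallskip\noindent\emph{The cover.}
Given two flags in $V$, choose a decomposition into lines adapted to both. It matches the graded lines of one flag isomorphically with those of the other, and the matching does not depend on the choice. The graded lines thus form a rank one local system $\cL$ on an $n$-sheeted cover $S_1$ of the $1$-skeleton of our triangulation of $C^\circ$.

Consider a triangle $(F_0,F_j,F_{j+1})$. There is a decomposition of $V$ into a plane $V_0$ and $n-2$ lines, compatible with all three flags. To get it, take lines adapted to $F_0$ and $F_j$, and let $V_0$ be the sum of the two at the step where $F_j$ changes. (If $F_j=F_{j+1}$, use any step.) The flags induce lines $l_0,l',l''$ in $V_0$.

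Call the triangle \emph{branched} if these three lines are distinct. This happens exactly when $F_j\ne F_{j+1}$ and $y_j=y_{j+1}$. Over an unbranched triangle there is a decomposition adapted to all three flags, so the cover and $\cL$ are trivial around it. Around a branched triangle, two sheets join into the cycle
$$l_0\to V_0/l'\to l''\to V_0/l_0\to l'\to V_0/l''\to l_0.$$
Choosing generators of the three lines with sum zero, we see that its holonomy is $-1$.

Attach a disc to each cycle of $S_1$ lying over the boundary of a triangle or over a boundary circle. We get a closed surface and a cover $\varpi:S\to C$, with one simple branch point in each of the $\beta$ branched triangles. The holonomy of $\cL$ around each face of $S$ is prescribed: it is $1$, $-1$, or some $t_{a,i}$.

On each component of $S$ these holonomies have product $1$, and the number of branch points is even. By genericity $S$ is connected. Its genus is
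$$\gamma=n(g-1)+1+\beta/2.$$
Let $\T$ be the variety of rank one local systems on $S_1$ with the prescribed holonomies. It is a torsor for $\rH^1(S,\C^*)$, and $\cL$ defines a map $Z\to\T$.

\smallskip\noindent\emph{The shape of a stratum.}
Choose a maximal tree in $S_1$. One graded line is trivialized by our normalization, and transport along the tree trivializes all the others. A point of $\T$ is now a labelling of the edges of $S_1$ by $\C^*$, equal to $1$ on the tree, with the prescribed holonomies.

Let $U\subset GL_n$ be the upper unitriangular group. Let $\widehat Z\to Z$ be the $U$-torsor of bases of $V$ which are adapted to $F_0$ and induce the given generators of its graded lines. A point of $\widehat Z$ over given labels consists of the following data.
\begin{itemize}
\item Decorated flags $x_0,\dots,x_{\kappa-1}\in GL_n/U$, with $x_0$ standard. Along each edge of the triangulation, their relative position in $U\backslash GL_n/U$ is dictated by the labels.
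\item For each arc $\epsilon$, an element $g_\epsilon\in GL_n$ carrying the decorated flags along one copy of $\epsilon$ to those along the other.
\end{itemize}

We choose these in order. The flag $F_{j+1}$ and the labels on the side from $j$ to $j+1$ determine $x_{j+1}$ from $x_j$. For an unbranched triangle, the labels on the edge from $0$ to $j+1$ are then automatically correct, by the holonomy condition. There are four cases.
\begin{itemize}
\item If the side has trivial relative position, then $F_{j+1}=F_j$.
\item If $|y_{j+1}|>|y_j|$, then $l'=l_0$, and $l''$ is any other line. This is an $\A^1$ of choices.
\item If $|y_{j+1}|<|y_j|$, then $l''=l_0$ is forced.
\item If the triangle is branched, then $l''$ is the graph of an isomorphism $l_0\to l'$. The label of $l_0\to V_0/l''$ determines this isomorphism, and every value occurs. The remaining labels are then correct by the holonomy condition.
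\end{itemize}
The first flag $F_1$ falls under one of the first two cases.

The walk $y_0,\dots,y_\kappa$ begins and ends at $1$, and $2\sum|w_\epsilon|$ sides have nontrivial relative position. So the length goes up $\sum|w_\epsilon|-\beta/2$ times.

Relative positions in $U\backslash GL_n/U$ multiply along a reduced word. So the pairs of decorated flags at the ends of the two copies of $\epsilon$ have the same relative position. An element $g_\epsilon$ matching these pairs also matches the intermediate decorated flags, by uniqueness. Such elements form a torsor for $U\cap w_\epsilon Uw_\epsilon^{-1}$, which has dimension $m-|w_\epsilon|$.

All of this works in families. Thus $\widehat Z\to\T$ is a tower of Zariski locally trivial fibrations in affine spaces, as is $\widehat Z\to Z$. In particular $Z$ is smooth, and
$$\dim Z=2\gamma-\beta/2+(2g+r-1)m-m=\gamma+\nu.$$
So $Z$ has codimension $\nu-\gamma$, and has the same cohomology and motive as $\T$.

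\smallskip\noindent\emph{The class $c$ on a stratum.}
Let $\theta\in\rH^2(Z,\Z)=\bigwedge^2\rH_1(S,\Z)$ be the intersection form. We claim that, with the appropriate sign for $\theta$,
\begin{equation}\label{eq:stratum}
c|_Z=\exp(-\theta),\qquad\hat c|_Z=\exp(-n\theta).
\end{equation}
Let $C'$ be $C^\circ$ minus a small disc about the barycentre of each branched triangle, and let $S'=\varpi^{-1}(C')$. Then $\cL$ extends to a family of local systems on $S'$. We construct a continuous isomorphism $\varpi_*\cL\cong\cE$ over $Z\times C'$.

Near a simplex $\sigma$, call a fibrewise isomorphism \emph{adapted to $\sigma$} if it splits the flags at all the vertices of $\sigma$ and induces the identity on their graded lines. Unless $\sigma$ is a branched triangle, these form a nonempty affine space, contained in the corresponding space for each face of $\sigma$. Choose one continuously over $Z$ for each such $\sigma$. Patch them by a partition of unity subordinate to the open stars of the barycentres in the barycentric subdivision. At any point the simplices involved form a chain. So the result is adapted to the smallest of them, and is an isomorphism.

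For a branched triangle, choose the decomposition of $V$ into $V_0$ and lines continuously over $Z$. Together with the generators of the graded lines of $F_0$, it identifies the triple of flags with a constant triple. Use a fixed isomorphism for that constant triple, patched from its vertices and edges as above. Give it weight one near the removed disc.

Along the boundary circles of $C^\circ$, our isomorphism is a splitting of the flag, and can serve in the definition of $\cE$. On each circle of $\partial S'$ the family $\cL$ is constant in $Z$. Extend it to a line bundle $\mathbb L$ on $Z\times S$ by gluing maps independent of the point of $Z$.

Let $\cE_0$ and $\mathbb L_0$ be the constant families given by a base point of $Z$. Over the discs of $C\setminus C'$ and their preimages, we have identified $\cE$ with $\cE_0$ and $\mathbb L$ with $\mathbb L_0$. These identifications are compatible with $\varpi_*\cL\cong\cE$ on the boundary. So $\cE-\cE_0$ and $\mathbb L-\mathbb L_0$ lift to classes in $K(Z\times C',Z\times\partial C')$ and $K(Z\times S',Z\times\partial S')$, and the first is the direct image of the second. The Chern character commutes with direct image under a finite covering. Hence
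$$\int_C\ch(\cE)=\int_S\ch(\mathbb L)+\mathrm{const}.$$

The class $c_1(\mathbb L)$ has no component in $\rH^2(Z)$. Its component in $\rH^1(Z)\otimes\rH^1(S)$ is the tautological perfect pairing, since $\cL$ is pulled back from $\T$. So the right side is $\mathrm{const}-\theta$. As $\cE_{p_1}$ is trivial on $Z$, Riemann--Roch gives $\ch(\pi_!\cE)|_Z=\mathrm{const}-\theta$. Since $\rH^*(Z,\Z)$ is torsion free, \eqref{eq:stratum} follows.

\smallskip\noindent\emph{Conclusion.}
Let $Z$ be a smooth closed subvariety of codimension $\delta$ in a smooth variety $Y$. The coniveau complexes fit in an exact sequence of $\rH^*(Y,R)$-modules
\begin{equation}\label{eq:loc}
0\to E_1^{s-\delta,k-\delta}(Z)\to E_1^{s,k}(Y)\to E_1^{s,k}(Y\setminus Z)\to0.
\end{equation}
The $E_2$ page is invariant under Zariski locally trivial fibrations in affine spaces, by \cite[Prop.~8.6]{Ro} and Mayer--Vietoris. Applying \eqref{eq:loc} to $Y\times\{0\}\subset Y\times\A^1$ then shows that $E_2$ of a torus is concentrated in $s=0$.

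So for a stratum $Z$, the $E_2$ page is $\rH^*(Z,R)$, placed in $s=0$. It is Lefschetz with centre $\gamma$, by \eqref{eq:stratum} and Lemma \ref{lem:formal}(a). The shift by $\delta=\nu-\gamma$ in \eqref{eq:loc} moves the centre to $\nu$. Add the strata one at a time, and apply the five lemma to \eqref{eq:L} in the long exact sequence of $E_2$ terms. This proves the first two assertions of Lemma \ref{lem:betti}. The last follows in the same way from the Gysin triangles. \qed

\subsection*{Appendix: torsion and weights}

\begin{proof}[Proof of Lemma \ref{lem:torsion}]
We use the decomposition of the diagonal, as in \cite{Ma}; see also \cite{GrS} for closed curves. In the closed case, take $D=0$ below.

Scaling the Higgs field gives a $\C^*$ action for which limits at $0$ exist. The components $F$ of its fixed locus are smooth and projective. The moduli space is paved by affine bundles over the $F$, and the resulting Gysin sequences split rationally by purity. If each $\rH^*(F,\Z)$ is torsion free, the connecting maps therefore vanish integrally, and the lemma follows.

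A point of $F$ is a graded parabolic Higgs bundle, with Higgs field of degree one. For two points $E,E'$ of $F$, consider the complex
$$\mathcal{P}ar\mathcal Hom^0(E,E')\longrightarrow\mathcal{SP}ar\mathcal Hom^1(E,E')\otimes K_C(D)$$
of parabolic maps of degree $0$ and strongly parabolic maps of degree $1$. Its $\rH^2$ is dual to the space of Higgs maps $E'\to E$ of degree $-1$. By stability a nonzero one would be an isomorphism. That is impossible, since the graded pieces of $E$ and $E'$ have the same ranks. Likewise $\rH^0$ vanishes off the diagonal. On the diagonal, $\rH^0=\C$ and $\rH^1=TF$.

So the direct image of this complex on $F\times F$ is represented by a map of vector bundles $\mathcal U^0\to\mathcal U^1$, whose ranks differ by $\dim F-1$. Over its degeneracy scheme, the kernel gives an isomorphism of the two families up to a line bundle. So that scheme is the diagonal. By Porteous' formula,
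$$[\Delta]=c_{\dim F}(\mathcal U^1-\mathcal U^0).$$

The K-theory of $C$ is free. By the K\"unneth formula, $\mathcal U^1-\mathcal U^0$ is therefore a sum of external products of classes in $K^*(F)$. Such a sum is pulled back along a product of two maps from $F$ to products of Grassmannians and unitary groups, and these have torsion free cohomology. Hence $[\Delta]=\sum a_i\times b_i$ with integral classes $a_i,b_i$. Every class $z$ then equals $\sum\pm(\int za_i)\,b_i$, which vanishes if $z$ is torsion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
We work in Voevodsky's category of geometric motives over $\C$, with integer coefficients \cite{Vo}. By \cite{Bo}, the weight filtration on Betti cohomology extends functorially to this category. It comes from a spectral sequence whose $E_2$ terms are cohomological functors.

Write $\mathbf W^{j,w}$ for the $E_2$ term of total degree $j$ and weight $w$, so that $\gr^W_w\rH^j$ is a subquotient of it. For $\Z(k)[l]$ it vanishes unless $(j,w)=(l,2k)$. For a smooth variety it vanishes unless $w\le2j$, as one sees from a normal crossings compactification. Put $s=j-k$.

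The motive of $Y$ with supports in a closed subset of codimension at least $s$ is an iterated extension of motives $M(Z)(\delta)[2\delta]$, with $Z$ smooth and $\delta\ge s$. For these, $\mathbf W^{j,w}=0$ unless $w\le2(j-\delta)\le2k$. This proves the first inclusion.

For the second, call $l-k'$ the \emph{level} of $\Z(k')[l]$. The motivic cohomology of a field vanishes in degrees exceeding the weight. So $\Hom(T,T'[1])=0$ for Tate motives $T,T'$ when the level of $T'$ is at least that of $T$. We may thus reorder the extensions to get a triangle
$$M'\to M(Y)\to M'',$$
where $M'$ is built from levels less than $s$ and $M''$ from levels at least $s$.

We have $\mathbf W^{j,w}(M')=0$ for $w\le2k+1$. So a class $z\in W_{2k+1}\rH^j(Y,R)$ vanishes on $M'$, and comes from $\rH^j(M'',R)$.

Let $O\subset Y$ range over the open sets with complement of codimension at least $s$. By the motivic coniveau spectral sequence, $\varinjlim\Hom(M(O),\Z(k')[l])$ is built from subquotients of sums of groups $\rH^{l-2\delta}(\C(y),\Z(k'-\delta))$ with $\delta<s$. These vanish when $l-k'\ge s$. Hence $\varinjlim\Hom(M(O),M'')=0$. So the map $M(Y)\to M''$ vanishes on some $O$, and so does $z$.
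\end{proof}

\end{document}
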